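\documentclass[12pt]{article}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\vs}{\vspace{12pt}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cons}{\textbf{C}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\proof}{\textbf{Proof}}

\title{Naturality and Borel definability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Hodges and Shelah \cite{hosh:1}, \cite{hosh:2} asked when an algebraic
construction that is specified up to isomorphism can also be defined
explicitly.  They expected the answer to be `when it is natural', and their
test case was the algebraic closure of a field.  If every formula of set
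theory counts as explicit, this answer cannot be a theorem of ZFC, because a
definable well-ordering of the universe makes all constructions definable.
So the undefinability theorems of \cite{hosh:2} and its sequel
\cite{asgosh:1} are consistency results, and the structures that witness them
are added by forcing.

Here we take `explicit' to mean Borel, and we prove the expected answer in
ZFC.  Theorem~\ref{th:main} says that a construction on countable or separable
structures can be carried out by a Borel rule if and only if it can be made
into a Borel functor.  The proof also settles the test case:
\emph{there is a Borel field with no Borel algebraic closure}
(Theorem~\ref{th:field}).  This answers a question of Marker \cite{ma:1}.
The field has a definition without parameters, and its elements are real
numbers.  It is consistent with ZFC that this one field has no algebraic
closure definable from reals and ordinals, and under large cardinals it has
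no algebraic closure in $L(\R)$ (Theorem~\ref{th:models}).

\section{Borel constructions} \label{se:1}

We say `almost all' for `all outside a meagre set'.  Besides the
Kuratowski--Ulam theorem we need the following facts, which we give with their
numbers in Kechris \cite{ke:1}.  Here $X$ is Polish and $Z$ is standard Borel.
\begin{enumerate}
\item[(K1)] A Borel map between Polish spaces has a continuous restriction to
some comeagre set (8.38).
\item[(K2)] A Borel subset of a product of countably many Polish spaces, if it
is invariant under changes in finitely many factors, is meagre or comeagre
(8.47).
\item[(K3)] If $R \subseteq Z \times X$ is Borel, then so is the set of $v$
for which the section $R_v$ is comeagre (16.1).  If all sections are comeagre,
then $R$ contains the graph of a Borel map $Z \to X$ (18.7).
\item[(K4)] A Borel relation with countable sections is a countable union of
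graphs of Borel maps with Borel domains (18.10).
\end{enumerate}

In \cite{hosh:2} a construction is a class of structures $B$, each with a
distinguished part $B^-$ that determines $B$ up to isomorphism over $B^-$.
It is uniformisable if some formula picks, for each $A$ of the form $B^-$, one
particular $B$ with $B^- = A$.  The difficulty is that $A$ comes with no
preferred listing of its elements.

To find the Borel version of this, suppose that $A$ is countable and its
elements are coded by reals; different reals may code the same element.  A
name $x$ for $A$ is a list of codes, one for each element.  It determines a
copy $A_x$ of $A$ on $\omega$.  Two names $x, y$ for the same structure
determine an isomorphism $\alpha(x,y) : A_y \to A_x$.  A uniformising rule
should turn names for the same $A$ into names for the same $B$.  So it should
provide structures $B_x$ and isomorphisms $\beta(x,y)$ that extend the $A_x$
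and $\alpha(x,y)$.  The following definitions say this in a form that also
covers separable metric structures.

A \emph{Borel construction} $\cons$ consists of
\begin{enumerate}
\item Polish groups $G$, $H$ and a continuous homomorphism $\nu : G \to H$;
\item standard Borel spaces $\B$, $\A$ with Borel actions of $G$, $H$
respectively;
\item a Borel map $B \mapsto B^-$ from $\B$ to $\A$ with
$(gB)^- = \nu(g)B^-$.
\end{enumerate}
We shall not need to assume that $B^-$ determines $B$.

Let $E$ be a Borel equivalence relation on a standard Borel space.  A
\emph{cocycle} on $E$ is a map $\alpha$ from $E$ to a group such that
$\alpha(x,y)\alpha(y,z) = \alpha(x,z)$.  A \emph{family in} $\A$ consists of
such an $E$, a Borel map $x \mapsto A_x \in \A$, and a Borel cocycle
$\alpha : E \to H$ with $\alpha(x,y)A_y = A_x$.  A \emph{lifting} of it is a
family $(E,B_x,\beta)$ in $\B$ with $B_x^- = A_x$ and $\nu\beta = \alpha$.
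We call $\cons$ \emph{Borel uniformisable} if every family in $\A$ has a
lifting.
\vs

\textbf{Example 1}.  Take a Borel class $\B$ of structures $B$ with universe
$\omega + \omega$, in a countable language, where $B^-$ has universe $\omega$.
Let $H$ be the group of permutations of $\omega$, let $G$ be the group of
permutations of $\omega + \omega$ that preserve $\omega$, and suppose that
$\B$ is $G$-invariant.  Let $\A$ be an $H$-invariant Borel class containing
all the $B^-$, and let $\nu$ be restriction.  There may be continuum many
isomorphism types in $\A$.
\vs

\textbf{Example 2}.  Any continuous homomorphism $\nu : G \to H$ of Polish
groups gives a Borel construction in which $\A$ and $\B$ are single points.
The unitype constructions of \cite{hosh:2} on countable structures correspond
to the restriction maps $\Aut(B) \to \Aut(B^-)$.  The same applies when $B$ is
a separable complete metric structure.
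\vs

We also consider single structures of the size of the continuum; see
\cite{moni:1} for a survey.  A \emph{Borel structure} is one whose universe is
a standard Borel space and whose operations are Borel.  A \emph{Borel quotient
structure} has universe $T/{\sim}$, where $T$ is standard Borel, and $\sim$
and the pullbacks to $T$ of the graphs of the operations are Borel.  A map
between such structures is Borel if the pullback of its graph is Borel.  A
\emph{Borel algebraic closure} of a Borel field $F$ is a Borel field together
with a Borel embedding of $F$ that makes it an algebraic closure of $F$.  In
the same way, whenever we say that an extension is Borel or definable, the
embedding is included.

\section{Splitting and naturality} \label{se:2}

A \emph{splitting} of $\nu : G \to H$ is a homomorphism $s : H \to G$ with
$\nu s(h) = h$ for all $h$.  Hodges and Shelah call a construction natural if
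each restriction map $\Aut(B) \to \Aut(B^-)$ has a splitting.

We call $\cons$ \emph{Borel natural} if there are Borel maps
$\Phi : \A \to \B$ and $s : H \times \A \to G$ such that for all $A, h, h'$,
\begin{equation} \label{eq:nat}
\begin{array}{ll}
\Phi(A)^- = A, & \nu s(h,A) = h, \\[3pt]
s(h,A)\Phi(A) = \Phi(hA), \quad & s(h'h,A) = s(h',hA)\,s(h,A).
\end{array}
\end{equation}
Thus $(\Phi,s)$ is a functor on isomorphisms, and it is a right inverse of
$B \mapsto B^-$.
\vs

\textbf{Example 3}.  Let $p$ be a prime, and let $k$ be a field containing a
primitive $p^2$-th root of unity $\xi$.  Put $\zeta = \xi^p$.  The
automorphism $t \mapsto \zeta t$ of $k(t)$ has order $p$.  Any extension of it
to the algebraic closure multiplies $t^{1/p}$ by a $p$-th root of $\zeta$, and
so cannot have order $p$.  Hence algebraic closure is not natural.  The
obstruction is that $\Z/p^2\Z \to \Z/p\Z$ has no splitting.  This map has a
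commutative kernel, so it does split weakly in the sense of \cite{hosh:2}, and
the main theorem of that paper does not detect it.

\begin{theorem} \label{th:main}
A Borel construction is Borel uniformisable if and only if it is Borel
natural.
\end{theorem}

From right to left this is immediate: put $B_x = \Phi(A_x)$ and
$\beta(x,y) = s(\alpha(x,y),A_y)$.  We note two consequences of the converse.

\begin{corollary} \label{co:polish}
Let $\nu : G \to H$ be a continuous homomorphism of Polish groups.  Every
Borel cocycle into $H$ lifts to a Borel cocycle into $G$ if and only if $\nu$
has a continuous splitting.
\end{corollary}

\proof.  Apply the theorem to Example 2.  Borel homomorphisms between Polish
groups are continuous (\cite{ke:1}, 9.10).  $\Box$

\begin{corollary} \label{co:hs}
Let $\cons$ be as in Example 1, and suppose that each $B$ is determined up to
isomorphism over $B^-$.  If $\cons$ is Borel uniformisable, then every
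restriction map $\Aut(B) \to \Aut(B^-)$ has a continuous splitting.
\end{corollary}

\proof.  We can assume $B = \Phi(A)$, and then $h \mapsto s(h,A)$ is a Borel
splitting.  $\Box$
\vs

By Harrison-Trainor, Miller and Montalb\'an \cite{hamimo:1}, every continuous
homomorphism $\Aut(A) \to \Aut(B)$, for countably infinite structures $A$ and
$B$, comes from an infinitary interpretation of $B$ in $A$.  So for each
isomorphism type a Borel rule yields an explicit definition in the
model-theoretic sense.

Sections \ref{se:3} and \ref{se:4} prove Theorem~\ref{th:main}.  Sections
\ref{se:5}--\ref{se:7} deal with single Borel fields, and section \ref{se:8}
draws the conclusions.

\section{Untwisting a cocycle} \label{se:3}

Let $Y$ be a nonempty Polish space and put $X = Y^{\omega \times \omega}$.
We fix a countable base of nonempty open sets of $X$, each depending on
finitely many coordinates.  The sets $\{n\} \times \omega$ are the
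\emph{columns}, and $C_n$ is the union of the first $n$ columns.  A subset of
$\omega \times \omega$ is \emph{small} if it has finite intersection with all
but finitely many columns.  We write $x \approx y$ if $x$ and $y$ agree
outside a small set.  We call them \emph{tail-equivalent} if they agree
outside some $C_n$.  By (K2), a tail-invariant Borel map from a comeagre
tail-invariant Borel subset of $X$ to a standard Borel space takes one value
at almost all points.  We call this its \emph{generic value}.

We write $x[S,y]$ for the point that agrees with $y$ on $S$ and with $x$
elsewhere.  The map $(x,y) \mapsto x[S,y]$ is continuous and open, so
preimages of meagre sets under it are meagre.

Let $K$ be any Polish group and $\beta$ a Borel cocycle from $\approx$ to $K$.
Choose a compatible left-invariant metric $d$ on $K$, and put $|g| = d(g,1)$,
so that $|g^{-1}| = |g|$.  The metric $d(g,h) + d(g^{-1},h^{-1})$ is complete
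(\cite{beke:1}, section 1.2).

Our aim is to make $\beta$ trivial on tail-equivalent pairs.  We use two kinds
of small set: those with all columns finite, and the sets $C_n$.  The argument
is in the spirit of Kechris and Louveau \cite{kelo:1}, who showed that
tail-equivalence of sequences of reals is not Borel reducible to the orbit
relation of a Polish group.

\begin{lemma} \label{le:cont}
For each small set $S$ there are a comeagre set $D_S \subseteq X$ and a
continuous map $u : D_S \to K$ such that $\beta(x,x') = u(x)u(x')^{-1}$
whenever $x, x' \in D_S$ agree outside $S$.
\end{lemma}

\proof.  Fix any point $o$ of $X$, put $u(x) = \beta(x,x[S,o])$, and use (K1).
$\Box$
\vs

Let $\varepsilon > 0$.  We call a pair $(U,N)$ \emph{$\varepsilon$-good} if
$U$ is a basic open set depending only on coordinates in $C_N$, and whenever
$n \geqslant m \geqslant N$ we have
\[ |\beta(x,x[C_n \setminus C_m,y])| \leqslant \varepsilon \quad
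\textrm{for almost all } (x,y) \in U \times X. \]

\begin{lemma} \label{le:good}
For every nonempty open set $O \subseteq X$ there is an $\varepsilon$-good
pair $(U,N)$ with $U \subseteq O$.
\end{lemma}

\proof.  We claim that there are a basic $U \subseteq O$ and an $N$, with $U$
depending only on $C_N$, such that for every \emph{finite} set $S$ disjoint
from $C_N$,
\begin{equation} \label{eq:fin}
|\beta(x,x[S,y])| \leqslant \varepsilon \quad
\textrm{for almost all } (x,y) \in U \times X.
\end{equation}
Suppose not.  List the basic subsets of $O$ as $U_j$ ($j < \omega$), with each
occurring infinitely often.  For each $j$ there is a finite set $S_j$ disjoint
from $C_j$ such that the Borel set
\[ W_j = \{(x,y) : |\beta(x,x[S_j,y])| > \varepsilon\} \]
is nonmeagre in $U_j \times X$.  Membership in $W_j$ depends on $y$ only
through its values on $S_j$.  So $W_j$ is nonmeagre in $U_j \times V$ for each
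basic $V$ that depends only on $C_j$.  It follows that for each $m$ the set
$\bigcup_{j > m} W_j$ is nonmeagre in every nonempty open subset of
$O \times X$, and hence comeagre in $O \times X$.  Thus almost all
$(x,y) \in O \times X$ lie in infinitely many $W_j$.

On the other hand $S = \bigcup_j S_j$ has all its columns finite, so it is
small.  For almost all $(x,y)$, the point $x$ and all the points $x[S_j,y]$
lie in $D_S$.  Since $x[S_j,y]$ converges to $x$, Lemma~\ref{le:cont} shows
that $\beta(x,x[S_j,y])$ converges to $1$.  This contradiction proves the
claim.

Now let $n \geqslant m \geqslant N$, and write $T = C_n \setminus C_m$ as an
increasing union of finite sets $T_j$.  For almost all $(x,y)$ the points $x$,
$x[T,y]$ and $x[T_j,y]$ lie in $D_T$, and then $\beta(x,x[T_j,y])$ converges
to $\beta(x,x[T,y])$.  So (\ref{eq:fin}) holds with $T$ in place of $S$.
$\Box$

\begin{lemma} \label{le:limit}
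For almost all $(x,y) \in X \times X$, the sequence $\beta(x,x[C_n,y])$
converges in $K$.
\end{lemma}

\proof.  Put $x_n = x[C_n,y]$ and $g_n = \beta(x,x_n)$.  Let $\varepsilon$
range over the positive rationals.  Almost all $(x,y)$ have the following
properties.
\begin{enumerate}
\item[(a)] For every $\varepsilon$, each of $x$ and $y$ lies in the set $U$ of
some $\varepsilon$-good pair.
\item[(b)] If $(U,N)$ is $\varepsilon$-good, $x \in U$ and $n \geqslant N$,
then $|\beta(x,x[C_n \setminus C_N,y])| \leqslant \varepsilon$.
\item[(c)] If $(U,N)$ is $\varepsilon$-good, $y \in U$ and
$n \geqslant m \geqslant N$, then $|\beta(x_m,x_n)| \leqslant \varepsilon$.
\item[(d)] All the points $x[C_n \setminus C_m,y]$ and $y[C_m,x]$ lie in all
the sets $D_{C_N}$.
\end{enumerate}
Here (a) comes from Lemma~\ref{le:good}.  For (c), apply the definition of
goodness to the pair $(x[C_m,y],y[C_m,x])$, which is the image of $(x,y)$
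under a homeomorphism of $X \times X$.

Fix such a pair $(x,y)$.  We have $d(g_m,g_n) = |\beta(x_m,x_n)|$.  So by (a)
and (c) the sequence $(g_n)$ is $d$-Cauchy.

It remains to show that $(g_n^{-1})$ is $d$-Cauchy.  Take an
$\varepsilon$-good pair $(U,N)$ with $x \in U$, and for $n \geqslant N$ put
$z_n = x[C_n \setminus C_N,y]$.  Then
$g_n^{-1} = \beta(x_n,z_n)\beta(z_n,x)$, so by (b),
\[ d(g_n^{-1},\beta(x_n,z_n)) \leqslant \varepsilon. \]
The points $x_n$ and $z_n$ agree outside $C_N$, and they converge to $y$ and
$y[C_N,x]$ respectively.  By (d) and Lemma~\ref{le:cont}, the sequence
$\beta(x_n,z_n)$ converges.  Hence $d(g_m^{-1},g_n^{-1}) < 3\varepsilon$ for
all large $m$ and $n$.  $\Box$

\begin{corollary} \label{co:untwist}
Let $Z$ be a standard Borel space, and let $\beta_v$ $(v \in Z)$ be cocycles
from $\approx$ to $K$, with $\beta_v(x,y)$ Borel in $(v,x,y)$.  Then there are
a Borel set $D \subseteq Z \times X$, whose sections $D_v$ are comeagre and
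tail-invariant, and a Borel map $f : D \to K$ such that
\begin{equation} \label{eq:untwist}
f(v,x') = \beta_v(x',x)f(v,x)
\end{equation}
whenever $x, x' \in D_v$ are tail-equivalent.
\end{corollary}

\proof.  By Lemma~\ref{le:limit}, the Kuratowski--Ulam theorem and (K3), there
is a Borel map $v \mapsto y_v$ such that for each $v$ the limit
\[ f(v,x) = \lim_n \beta_v(x,x[C_n,y_v]) \]
exists for almost all $x$.  Let $D$ be the set where it exists.  If $x$ and
$x'$ are tail-equivalent, then $x[C_n,y_v] = x'[C_n,y_v]$ for all large $n$.
So the cocycle identity gives both the invariance of $D_v$ and
(\ref{eq:untwist}).  $\Box$

\section{The generic family} \label{se:4}

Let $\cons$ be a Borel construction.  As in section 5 of \cite{hosh:2}, we
make a generic copy of each $A$, in which small changes are ignored and
automorphisms can be imitated on a final segment.  The small subsets of
$\omega \times \omega$ take the place of the bounded subsets of an uncountable
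cardinal.

Take $Y = H$ in the previous section.  The group $H$ acts on $X$ by left
multiplication in every coordinate.  Each $h$ acts as a homeomorphism that
preserves $\approx$ and tail-equivalence.  On $\A \times X$ we put
\[ (A',x') \mathrel{E} (A,x) \quad \textrm{iff} \quad
A' = hA \textrm{ and } x' \approx hx \textrm{ for some } h \in H. \]
This $h$ is unique, since it is the value that $x'(n,j)x(n,j)^{-1}$ takes
outside a small set.  So $E$ is a Borel equivalence relation, and
$\alpha((A',x'),(A,x)) = h$ is a Borel cocycle.  With the map
$(A,x) \mapsto A$ these form a family in $\A$, the \emph{generic family}.

\begin{lemma} \label{le:generic}
If the generic family has a lifting, then $\cons$ is Borel natural.
\end{lemma}

\proof.  Let $(E,B_{A,x},\beta)$ be a lifting.  For $x \approx y$ put
$\beta_A(x,y) = \beta((A,x),(A,y))$.  These cocycles take their values in the
kernel $K$ of $\nu$, which is a Polish group.  Take $D$ and $f$ from
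Corollary~\ref{co:untwist}.  For fixed $A$ and $h$, consider the two functions
\[ x \mapsto f(A,x)^{-1}B_{A,x}, \qquad
x \mapsto f(hA,hx)^{-1}\,\beta((hA,hx),(A,x))\,f(A,x). \]
Each is defined on a comeagre tail-invariant Borel set, and is tail-invariant
by (\ref{eq:untwist}).  Let $\Phi(A)$ and $s(h,A)$ be their generic values.
The maps $\Phi$ and $s$ are Borel by (K3).

The first two equations of (\ref{eq:nat}) hold because $f$ takes values in
$K$.  For the other two, fix $A$, $h$ and $h'$.  For almost all $x$ we can
compute $\Phi(A)$, $s(h,A)$ and $s(h'h,A)$ at $x$, and $\Phi(hA)$ and
$s(h',hA)$ at $hx$.  Then
\[ s(h,A)\Phi(A) = f(hA,hx)^{-1}B_{hA,hx} = \Phi(hA), \]
and the last equation is the cocycle identity for $\beta$ at the three points
$(h'hA,h'hx)$, $(hA,hx)$ and $(A,x)$.  $\Box$
\vs

This proves Theorem~\ref{th:main}.  The last step, in which an invariant
function is seen to be constant, is familiar from cocycle superrigidity in
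ergodic theory.  For finite $G$ and $H$ one can in fact deduce
Corollary~\ref{co:polish} from Popa's theorem \cite{po:1} on Bernoulli shifts,
applied to $H \times SL_3(\Z)$.  Popa's theorem restricts the target group,
whereas Lemma~\ref{le:limit} holds for all Polish groups.

\section{The field} \label{se:5}

The structures in a generic family have equivalence classes as their elements,
and these cannot be told apart in a Borel way.  The elements of a Borel field
can be taken to be reals, and so they come linearly ordered.  Nevertheless we
can build a generic family into a Borel field, by coding it in the
multiplicative group modulo $p$-th powers.

Fix a prime $p$ and a prime field of characteristic other than $p$.  Let $k$
be the result of adjoining a primitive $p^2$-th root of unity $\xi$, and put
$\zeta = \xi^p$.  For example we can take $p = 2$ and $k = \Q(i)$.  Let
$X = (\Z/p\Z)^{\omega \times \omega}$, and identify each $i \in \Z/p\Z$ with a
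constant function.  When $H = \Z/p\Z$ and $\A$ is a point, the generic family
is given by
\[ y \mathrel{E} x \textrm{ and } \alpha(y,x) = i \quad \textrm{iff} \quad
y \approx x + i. \]

Using the axiom of choice, take a union $X'$ of $\approx$-classes that
contains exactly one of $x, x+1, \ldots, x+p-1$ for each $x$.  Let $r_x$
($x \in X'$) be independent indeterminates over $k$.  For $x \approx y$ in
$X'$ and $i \in \Z/p\Z$ put
\[ t_{x+i} = \zeta^i r_x^p, \qquad s_{x+i,y+i} = r_x/r_y. \]
This defines $t_x$ and $s_{x,y}$ for all $x \approx y$ in $X$, and we have
\begin{equation} \label{eq:rel}
t_{x+1} = \zeta t_x, \quad s_{x+1,y+1} = s_{x,y}, \quad
s_{x,y}s_{y,z} = s_{x,z}, \quad s_{x,y}^p = t_x/t_y.
\end{equation}
Let $F$ be the field generated over $k$ by the $t_x$ and $s_{x,y}$.  Let
$\Lambda$ be the multiplicative group generated by these elements and $\xi$.
The torsion subgroup of $\Lambda$ is $\langle \xi \rangle$.  We shall see that
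the choice of $X'$ has no effect on the relations between the generators.

\begin{lemma} \label{le:code}
Let $T/{\sim}$ be a Borel quotient structure, and let $\supp$ be a
countable-to-one Borel map from $T$ to the finite subsets of a standard Borel
space.  Suppose that in each $\sim$-class there is a member whose support is
included in the supports of all the others.  Then $\sim$ has a Borel
transversal, so that $T/{\sim}$ is a Borel structure.
\end{lemma}

\proof.  By (K4) there is a Borel map $n : T \to \omega$ that is injective on
each fibre of $\supp$.  In each class take the members with least support, and
among them select the one with least $n$.  Whether $\tau$ is selected depends
only on the countably many $\tau'$ with $\supp(\tau') \subseteq \supp(\tau)$.
So by (K4) the set of selected elements is Borel.  $\Box$

\begin{lemma} \label{le:borel}
$F$ is a Borel field, in such a way that $\Lambda$ is a Borel subgroup and the
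maps $t$ and $s$ are Borel.  Their Borel definitions have no parameters and do
not depend on $X'$.
\end{lemma}

\proof.  By a name we mean a pair $(Q,\tau)$, where $Q$ is a finite subset of
$X$ closed under adding $1$, and $\tau$ is a formal quotient of polynomials
over $k$ in the generators with indices in $Q$, whose denominator has nonzero
value.  Its support is $Q$.

Given $Q$, pick any points $x_1, \ldots, x_m$ of $Q$, one from each $E$-class
that meets $Q$.  Consider the elements
\begin{equation} \label{eq:basis}
t_{x_j}, \quad s_{y,x_j} \qquad
(1 \leqslant j \leqslant m,\ y \in Q,\ y \approx x_j,\ y \neq x_j).
\end{equation}
Up to powers of $\zeta$ they are $r_{x_j'}^p$ and $r_{y'}/r_{x_j'}$, where
$y'$ denotes the translate of $y$ that lies in $X'$.  So they are
algebraically independent over $k$.  By (\ref{eq:rel}), every generator with
indices in $Q$ is a power of $\zeta$ times a product of integer powers of the
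elements (\ref{eq:basis}).  The exponents can be read off from the
restrictions to $Q$ of $\approx$ and $x \mapsto x+1$.  Hence these finite data
determine all polynomial relations between the generators.  It follows that
the names present $F$ as a Borel quotient field, with no reference to $X'$.

Next we find least supports.  The monomials in the $r_x$ with all exponents in
$\{0, \ldots, p-1\}$ form a basis of $k(r_x : x \in X')$ over
$k(r_x^p : x \in X')$.  The field $F$ is the span of those basic monomials
whose total degree in each $\approx$-class is divisible by $p$.  Any monomial
with this divisibility property, if its variables have indices in $Q$, is a
product of integer powers of generators with indices in $Q$.  So an element of
$F$ has a name with support $Q$ if and only if, as a rational function, it
depends only on variables with indices in $Q$.  There is a least such $Q$, and
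Lemma~\ref{le:code} applies.  We can number the names with support $Q$ by
using the lexicographic ordering of $Q$, so no parameters are needed.

Finally, an element with a name supported by $Q$ lies in $\Lambda$ if and only
if it is one of the countably many products of integer powers of $\xi$ and
generators with indices in $Q$.  So $\Lambda$ is Borel.  $\Box$
\vs

Taking (\ref{eq:basis}) for all $E$-classes at once, we see that as an
abstract field $F$ is just a purely transcendental extension of $k$.

By a \emph{root extension} we mean an abelian group containing $\Lambda$,
written multiplicatively, in which every $t_x$ has a $p$-th root and all
$p$-th roots of $1$ lie in $\langle \zeta \rangle$.  In such a group there are
at most $p^2$ solutions of $g^{p^2} = 1$, so they all lie in
$\langle \xi \rangle$.  The multiplicative group of any algebraically closed
field containing $F$ is a root extension.  So is any divisible hull of
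$\Lambda$, because each of its nontrivial subgroups meets $\Lambda$
nontrivially.

\begin{theorem} \label{th:field}
There is no Borel root extension.  Hence the Borel field $F$ has no Borel
algebraic closure, and the Borel abelian group $\Lambda$ has no Borel
divisible hull.
\end{theorem}

\proof.  Suppose there is one.  By (K4) we can choose a $p$-th root $\rho(x)$
of $t_x$ as a Borel function of $x$.  For $y \approx x+i$ put
\begin{equation} \label{eq:beta}
\beta(y,x) = \frac{\rho(y)}{s_{y,x+i}\,\rho(x)}.
\end{equation}
By (\ref{eq:rel}) we have $\beta(y,x)^p = t_{x+i}/t_x = \zeta^i$, and so
$\beta(y,x) \in \langle \xi \rangle$.  If also $z \approx y+j$, then
\[ s_{z,y+j}\,s_{y,x+i} = s_{z,y+j}\,s_{y+j,x+i+j} = s_{z,x+i+j}, \]
so that $\beta(z,y)\beta(y,x) = \beta(z,x)$.  Thus $\beta$ lifts the generic
family along the homomorphism $\langle \xi \rangle \to \Z/p\Z$ that takes
$\xi$ to $1$.  By Lemma~\ref{le:generic} this homomorphism splits.  That is
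impossible, since $\langle \xi \rangle$ is cyclic of order $p^2$.  $\Box$

\section{One Cohen real} \label{se:6}

We now allow any formula of set theory to define the extension, and any sets
to be its elements.  Then the cocycle (\ref{eq:beta}) need not be Borel, and
we need a different argument.  In any model of ZFC, $F$ and $\Lambda$ will
mean the structures given there by the definitions of Lemma~\ref{le:borel}.

\begin{theorem} \label{th:cohen}
Let $M$ be a countable transitive model of ZFC, and $N$ an extension of $M$ by
one Cohen real.  Then no root extension is definable in $N$ with parameters
from $M$.
\end{theorem}

\proof.  We take the conditions to be the finite partial maps from
$\omega \times \omega$ to $\Z/p\Z$, so that the generic object is a point $x$
of $X$.  Suppose that a condition $q_0$ forces that a certain formula, with
parameters in $M$, defines a root extension.  Take a name $\dot{\rho}$ that is
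forced by $q_0$ to be a $p$-th root of $t_{\dot{x}}$ in this extension.  For
each $M$-generic $x \supseteq q_0$, let $\rho(x)$ be the value of
$\dot{\rho}$.

Suppose $\gamma \in X \cap M$ vanishes on $\dom(q_0)$, and $\gamma \approx i$.
Then $x + \gamma$ is again generic and extends $q_0$, and
$M[x+\gamma] = M[x]$.  So $\rho(x)$ and $\rho(x+\gamma)$ lie in the same root
extension, and we can define $b(\gamma,x) = \beta(x+\gamma,x)$ by
(\ref{eq:beta}).  The calculations after (\ref{eq:beta}) show that
$b(\gamma,x) \in \langle \xi \rangle$, and that
\begin{equation} \label{eq:b}
b(\gamma,x)^p = \zeta^i, \qquad
b(\gamma'+\gamma,x) = b(\gamma',x+\gamma)\,b(\gamma,x).
\end{equation}
By translating $\dot{\rho}$ we obtain in $M$, uniformly in $\gamma$, a name
for $b(\gamma,x)$.

We work for the moment in $M$.  Let $\Gamma$ be the group of all
$\gamma \in X$ that vanish on $\dom(q_0)$ and have only finitely many nonzero
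entries in each column.  It is a product of countable groups, one for each
column.  We give these the discrete topology, so that $\Gamma$ is Polish.  For
each $\gamma \in \Gamma$, some extension of $q_0$ decides $b(\gamma,\dot{x})$.
There are only countably many conditions.  So by the Baire category theorem
there are $q_1 \supseteq q_0$ and $c \in \langle \xi \rangle$ such that
\[ \Sigma = \{\gamma \in \Gamma : q_1 \Vdash b(\gamma,\dot{x}) = c\} \]
is somewhere dense.  Choose $\gamma_0 \in \Sigma$ and $n$ so that
$\dom(q_1) \subseteq C_n$, and $\Sigma$ is dense among the elements of
$\Gamma$ that agree with $\gamma_0$ on $C_n$.  Put
\[ \Delta = \{\eta \in \Gamma : \eta \textrm{ vanishes on } C_n
\textrm{ and } \eta + \gamma_0 \in \Sigma\}. \]
Every finite partial map with domain disjoint from $C_n$ extends to a member
of $\Delta$.  Let $q_2$ be the translate $q_1 + \gamma_0$ of $q_1$.  Let
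$\delta \in X$ be $0$ on $C_n$ and $1$ elsewhere, so that $\delta \approx 1$.

Now let $x \supseteq q_2$ be generic and $\eta \in \Delta$.  Since
$x - \gamma_0$ extends $q_1$, we have
\[ c = b(\eta+\gamma_0,x-\gamma_0) = b(\eta,x)\,b(\gamma_0,x-\gamma_0)
= b(\eta,x)\,c. \]
So $b(\eta,x) = 1$.  Since $x + \delta$ also extends $q_2$, we have
$b(\eta,x+\delta) = 1$ too.  Expanding $b(\delta+\eta,x)$ in the two possible
ways by (\ref{eq:b}), we find that
\begin{equation} \label{eq:inv}
b(\delta,x+\eta) = b(\delta,x).
\end{equation}

Take $q_3 \supseteq q_2$ forcing a value $e$ for $b(\delta,\dot{x})$, and let
$q_4$ be the restriction of $q_3$ to $C_n$.  Then $q_4 \supseteq q_2$.  For
each generic $x \supseteq q_4$ there is $\eta \in \Delta$ with
$x + \eta \supseteq q_3$, and so $b(\delta,x) = e$ by (\ref{eq:inv}).  But if
$x$ extends $q_4$, then so does each $x + j\delta$.  Since $p\delta = 0$,
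(\ref{eq:b}) gives
\[ 1 = b(p\delta,x) = \prod_{j<p} b(\delta,x+j\delta) = e^p = \zeta, \]
a contradiction.  $\Box$
\vs

As usual, this proof can be read as a proof in ZFC of a statement about Cohen
forcing over the universe.

\section{Linear equations} \label{se:7}

One can ask which Borel fields do have Borel algebraic closures.  The next
theorem shows that this question contains the problem of solving linear
equations by Borel functions.

Let $Z$ be a standard Borel space, and regard the finite subsets of $Z$ as a
vector space over $\Z/2\Z$.  A \emph{Borel linear system} is a Borel subspace
$W$ together with a Borel linear map $c : W \to \Z/2\Z$.  A \emph{solution} is
a map $\ell : Z \to \Z/2\Z$ such that $\sum_{v \in w} \ell(v) = c(w)$ for all
$w \in W$.  By the axiom of choice there is always a solution.

\begin{theorem} \label{th:linear}
For each Borel linear system there is a Borel field which has a Borel
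algebraic closure if and only if the system has a Borel solution.
\end{theorem}

\proof.  Let $X$, $E$, $\alpha$ be as in section \ref{se:5} with $p = 2$, and
choose any solution $\ell$.  Let $R$ be the field of rational functions over
$\Q$ in variables $r_{vx}$ ($v \in Z$, $x \in X$).  Let $F'$ be the subfield
generated by the elements
\[ s_{vxy} = (-1)^{\ell(v)\alpha(x,y)}\,r_{vx}r_{vy} \quad
(x \mathrel{E} y), \qquad
u_{wx} = \prod_{v \in w} r_{vx} \quad (w \in W). \]
Since $s_{vxx} = r_{vx}^2$, the field $R$ is algebraic over $F'$.

First we make $F'$ Borel.  We use names as in Lemma~\ref{le:borel}, whose
supports now consist of a finite $Z_0 \subseteq Z$ and a finite
$Q \subseteq X$.  On $Q$ we can write $\alpha(x,y) = a(x) + a(y)$ for some map
$a$.  Let $\ell'$ be any solution of the finitely many equations with
$w \subseteq Z_0$.  Among the generators with indices from $Z_0$ and $Q$, the
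substitution
\[ r_{vx} \mapsto (-1)^{(\ell(v)+\ell'(v))a(x)}\,r_{vx} \]
fixes the $u_{wx}$, and it turns the $s_{vxy}$ into the elements defined in
the same way from $\ell'$.  So the polynomial relations between the generators
are Borel and do not depend on $\ell$.

Over $\Q(r_{vx}^2 : v \in Z, x \in X)$, the field $F'$ is spanned by the
squarefree monomials with the following property: for each $E$-class $C$, the
set of $v$ such that $r_{vx}$ occurs for an odd number of $x \in C$ belongs to
$W$.  Such a monomial, if its variables are indexed in $Z_0 \times Q$, can be
written in terms of generators with indices from $Z_0$ and $Q$.  (Use the
$s_{vxy}$ to move all occurrences in $C$ to one point of $C \cap Q$.)  So
least supports exist as before, and $F'$ is a Borel field by
Lemma~\ref{le:code}.

Suppose that there is a Borel solution, and take it as $\ell$.  It suffices to
find a Borel algebraic closure of $R$, in which $r_{vx}$ is a Borel function
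of $(v,x)$.  Fix a Borel linear ordering of the variables, and order $R$ so
that each variable exceeds every rational function of the earlier ones.  In
the real closure $R^*$ the variables are order-indiscernible, by quantifier
elimination.  Each element of $R^*(i)$ is named by a finite set of variables
and two definable functions of them, giving its real and imaginary parts.
Polynomial relations between such elements depend only on the functions and
the relative order of the variables, so they are Borel.  Each element is
algebraic over a least set of variables.  So Lemma~\ref{le:code} makes
$R^*(i)$ a Borel field.

Conversely suppose that $F'$ has a Borel algebraic closure.  To each Borel
cocycle $\beta : E \to \{1,-1\}$ we attach a sign $[\beta]$ as follows.  By
Corollary~\ref{co:untwist} there is a Borel map $f$ to $\{1,-1\}$, defined on
a comeagre tail-invariant Borel set, with $f(x') = \beta(x',x)f(x)$ for
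tail-equivalent $x, x'$.  Let $[\beta]$ be the generic value of the
tail-invariant function
\[ x \mapsto f(x+1)\,\beta(x+1,x)\,f(x). \]
The ratio of two choices of $f$ is tail-invariant, and hence constant almost
everywhere.  So $[\beta]$ does not depend on $f$.  It follows that
$[\beta\beta'] = [\beta][\beta']$, that $[\beta] = 1$ when
$\beta(x,y) = g(x)g(y)$ with $g$ Borel, and that $[(-1)^\alpha] = -1$.

By (K4) choose square roots $\rho_{vx}$ of $s_{vxx}$ in a Borel way, and put
\[ \beta_v(x,y) = \frac{s_{vxy}}{\rho_{vx}\rho_{vy}}, \qquad
g_w(x) = \frac{u_{wx}}{\prod_{v \in w}\rho_{vx}}. \]
These take values in $\{1,-1\}$.  Each $\beta_v$ is a cocycle, because
$s_{vxy}s_{vyz} = s_{vxz}s_{vyy}$.  For $w \in W$ we have
\[ \prod_{v \in w}\beta_v(x,y) = (-1)^{c(w)\alpha(x,y)}g_w(x)g_w(y), \]
and therefore $\prod_{v \in w}[\beta_v] = (-1)^{c(w)}$.  By
Corollary~\ref{co:untwist} and (K3), the map $v \mapsto [\beta_v]$ is Borel.
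Written additively, it is a Borel solution.  $\Box$
\vs

Greb\'{\i}k and Vidny\'anszky \cite{grvi:1} have shown that Borel solvability
of linear equations over a finite field is a $\Sigma^1_2$-complete problem.
So one should not expect a simple test for the existence of a Borel algebraic
closure.

\section{Answers to questions} \label{se:8}

Rabin \cite{ra:1} proved that every computable field has a computable
algebraic closure.  In 2010 Marker \cite{ma:1} asked whether every Borel field
has a Borel algebraic closure.  By Theorem~\ref{th:field} the answer is No.
It stays No if we allow quotient presentations and transcendental extensions.

\begin{theorem} \label{th:marker}
In every characteristic there is a Borel field with no Borel embedding in any
algebraically closed Borel quotient field.  There is also a Borel abelian
group with no Borel quotient divisible hull.
\end{theorem}

\proof.  Take $F$ and $\Lambda$, with $p$ different from the characteristic.
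The statement that given Borel codes describe a Borel quotient root extension
is $\Pi^1_2$ in the codes.  If it were true, then by Shoenfield's absoluteness
theorem it would remain true after adding a Cohen real.  This contradicts
Theorem~\ref{th:cohen}.  $\Box$
\vs

Hjorth and Nies \cite{hjni:1} showed that a complete Borel theory in an
uncountable language need not have a Borel model.  The diagram of $F$,
together with the axioms for algebraically closed fields, gives an example
that is strongly minimal.

Hodges \cite{ho:1} proved that no primitive recursive set function takes each
field to an algebraic closure, and asked about arbitrary formulas.  Theorem 30
of \cite{hosh:2} gives a model in which no formula does this for all fields at
once.  L\"auchli \cite{la:1} and Pincus \cite{pi:1} showed that without choice
there can be fields with no algebraic closure; their fields are made from
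urelements or from generic sets.  We can now get both kinds of failure from a
single Borel field.

\begin{theorem} \label{th:models}
Let $N$ be an extension of a countable transitive model of ZFC by $\aleph_1$
Cohen reals.
\begin{enumerate}
\item[(a)] In $N$, no algebraic closure of $F$ and no divisible hull of
$\Lambda$ is definable from reals and ordinals.
\item[(b)] It is consistent with ZF and dependent choice that some field whose
elements are reals has no algebraic closure.
\item[(c)] If there is a proper class of Woodin cardinals, then $F$ has no
algebraic closure in $L(\R)$.
\end{enumerate}
\end{theorem}

\proof.  Each real of $N$ is added by countably many of the Cohen reals.  So
it lies in an intermediate model over which $N$ is an extension by one Cohen
real, and (a) follows from Theorem~\ref{th:cohen}.  The model $L(\R)^N$
satisfies ZF and dependent choice, and each of its members is definable in $N$
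from a real and ordinals.  So by (a) it contains no algebraic closure of $F$,
which proves (b).  The same argument applies when we add $\aleph_1$ Cohen
reals to the universe.  By a theorem of Woodin (see \cite{lar:1}), if there is
a proper class of Woodin cardinals then set forcing does not change the theory
of $L(\R)$.  Since $F$ is defined without parameters, (c) follows.  $\Box$
\vs

Finally we return to the conjecture of \cite{hosh:1} that the uniformisable
constructions can be exactly the natural ones.  Theorem 2 of \cite{hosh:2}
refutes it when arbitrary formulas are allowed and naturality is tested one
structure at a time.  Theorem~\ref{th:main} shows that it is true, and
provable in ZFC, when both notions are taken in the Borel sense.  That theorem
concerns families of countable or separable structures.  For single Borel
structures we have no such general criterion.  For example we do not know
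whether every Borel abelian group of exponent $p$ has a Borel divisible hull.

\begin{thebibliography}{99}

\bibitem{asgosh:1} M. Asgharzadeh, M. Golshani and S. Shelah, Naturality and
definability III, arXiv:2309.02090.

\bibitem{beke:1} H. Becker and A. S. Kechris, \emph{The Descriptive Set Theory
of Polish Group Actions}, Cambridge University Press, 1996.

\bibitem{grvi:1} J. Greb\'{\i}k and Z. Vidny\'anszky, Complexity of linear
equations and infinite gadgets, preprint, 2025.

\bibitem{hamimo:1} M. Harrison-Trainor, R. Miller and A. Montalb\'an, Borel
functors and infinitary interpretations, \emph{J. Symbolic Logic} 83 (2018).

\bibitem{hjni:1} G. Hjorth and A. Nies, Borel structures and Borel theories,
\emph{J. Symbolic Logic} 76 (2011).

\bibitem{ho:1} W. Hodges, On the effectivity of some field constructions,
\emph{Proc. London Math. Soc.} 32 (1976).

\bibitem{hosh:1} W. Hodges and S. Shelah, Naturality and definability I,
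\emph{J. London Math. Soc.} 33 (1986).

\bibitem{hosh:2} W. Hodges and S. Shelah, Naturality and definability II,
arXiv:math/0102060.  Numbers refer to the draft of 13 November 2000.

\bibitem{ke:1} A. S. Kechris, \emph{Classical Descriptive Set Theory},
Springer, 1995.

\bibitem{kelo:1} A. S. Kechris and A. Louveau, The classification of
hypersmooth Borel equivalence relations, \emph{J. Amer. Math. Soc.} 10 (1997).

\bibitem{lar:1} P. B. Larson, \emph{The Stationary Tower}, American
Mathematical Society, 2004.

\bibitem{la:1} H. L\"auchli, Auswahlaxiom in der Algebra, \emph{Comment. Math.
Helv.} 37 (1962).

\bibitem{ma:1} D. Marker, message to the FOM list, March 2010,\\
\texttt{cs.nyu.edu/pipermail/fom/2010-March/014428.html}.

\bibitem{moni:1} A. Montalb\'an and A. Nies, Borel structures: a brief survey,
in \emph{Effective Mathematics of the Uncountable}, Lecture Notes in Logic,
Cambridge University Press, 2013.

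\bibitem{pi:1} D. Pincus, Zermelo-Fraenkel consistency results by
Fraenkel-Mostowski methods, \emph{J. Symbolic Logic} 37 (1972).

\bibitem{po:1} S. Popa, Cocycle and orbit equivalence superrigidity for
malleable actions of $w$-rigid groups, \emph{Invent. Math.} 170 (2007).

\bibitem{ra:1} M. O. Rabin, Computable algebra, general theory and theory of
computable fields, \emph{Trans. Amer. Math. Soc.} 95 (1960).

\end{thebibliography}

\end{document}
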